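\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle\zeta\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title[Polynomial bounds for geometric sets]{Polynomial bounds for geometric sets of elliptic equations with square-Dini coefficients}
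\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a codimension two Minkowski estimate for critical sets of solutions to $\dv(A\nabla u)=0$ with a constant that is polynomial in the doubling index $\Lambda$. For Lipschitz or H\"older coefficients, this replaces the bound $C^{\Lambda^2}$ of Naber--Valtorta and Huang--Jiang by $C\Lambda^{p}$. The estimate holds below an explicit scale whenever the modulus of continuity of $A$ satisfies $\int_0\omega(t)^2\,dt/t<\infty$, which is weaker than the Dini condition. We deduce the corresponding estimates for singular and nodal sets. Examples show that the square-Dini condition is the exact threshold for finite measure.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $u\in W^{1,2}(B_4)$ be a weak solution of
\begin{equation}\label{eq}
\dv(A\nabla u)=0\quad\text{in }B_4\subset\R^n,\ n\ge2,\qquad A=A^T,\qquad (1+\lambda)^{-1}I\le A\le(1+\lambda)I .
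\end{equation}
We are interested in the size of its nodal, critical and singular sets
\[
Z(u)=\{u=0\},\qquad C(u)=\{x:\osc_{B_\rho(x)}u=O(\rho^{1+a})\text{ for some }a>0\},\qquad S(u)=Z(u)\cap C(u).
\]
This definition of $C(u)$ makes sense when $u$ is not $C^1$. For Dini coefficients it agrees with $\nabla u(x)=0$ at the points we consider, see Corollary \ref{order}.

Lin \cite{Lin} conjectured that for Lipschitz coefficients $\mathcal H^{n-2}(S(u)\cap B_{1})$ is at most quadratic in the frequency. Finiteness for smooth coefficients is due to Han--Hardt--Lin \cite{HHL}, and for critical sets to Hardt, M. and T. Hoffmann-Ostenhof and Nadirashvili \cite{HHHN}. For Lipschitz coefficients, Cheeger--Naber--Valtorta \cite{CNV} obtained Minkowski estimates with a small loss in the exponent. Naber--Valtorta \cite{NV} removed the loss, with constant $C^{\Lambda^2}$. Under a doubling assumption, their estimate was extended to H\"older coefficients by Huang--Jiang \cite{HJ}. It was then extended to Dini coefficients by Jiang--Wang \cite{JW} and, for singular sets, by Wang--Zhu \cite{WZ}.

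Much more is known in the analytic case. Shen--Zhuge \cite{SZ} proved a near-quadratic bound for harmonic functions, and Foster--Greilhuber--Jiang--Wang \cite{FGJW} proved the quadratic bound. These papers also describe earlier quasi-polynomial and polynomial bounds for harmonic functions. Both proofs rely on analyticity. To our knowledge, $C^{\Lambda^2}$ has remained the best bound for non-analytic coefficients, even smooth ones. For nodal sets and Lipschitz coefficients, a polynomial bound is due to Logunov \cite{Lo}.

We assume that $|A(x)-A(y)|\le\omega(|x-y|)$, where $\omega$ is nondecreasing and \emph{square-Dini}:
\begin{equation}\label{sqdini}
\Omega(r):=\omega(r)^2+\int_0^r\frac{\omega(t)^2}{t}\,dt<\infty .
\end{equation}
Unique continuation can fail in this class, so a doubling condition is needed. For $\Lambda\ge1$, let $E_\Lambda$ be the set of $x\in B_1$ such that
\begin{equation}\label{doub}
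0<\int_{B_{2\rho}(x)}|u-u(x)|^2\le 2^n4^{\Lambda}\int_{B_\rho(x)}|u-u(x)|^2\qquad\text{for all }0<\rho\le1 .
\end{equation}
The doubling assumption of \cite{JW} for critical sets gives $E_\Lambda=B_1$. Their assumption for nodal sets gives $Z(u)\cap B_1\subset E_\Lambda$.

\subsection{Critical sets and singular sets}
\begin{theorem}\label{main}
There are $p=p(n)$ and $C=C(n,\lambda)$ with the following property. Assume \eqref{eq} and \eqref{sqdini}, and let $r_0\in(0,1]$ satisfy $\Omega(r_0)\le(C\Lambda)^{-p}$. Then for all $0<r\le1$,
\[
\Vol\big(B_r(C(u)\cap E_\Lambda)\big)\le C\Lambda^{p}\,r_0^{-2}\,r^2 .
\]
In particular, $\mathcal H^{n-2}(C(u)\cap E_\Lambda)\le C\Lambda^pr_0^{-2}$, and the same bounds hold for $S(u)\cap E_\Lambda$.
\end{theorem}

Theorem 1.5 of \cite{JW} assumes the Dini condition. It gives the bound $C^{\Lambda^2}r_0^{-n}r^2$, where the Dini integral at scale $r_0$ must be as small as $C^{-\Lambda^2}$. Theorem \ref{main} improves the constant, the scale and the class of coefficients.

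\begin{corollary}\label{lip}
If $A\in C^{0,\alpha}$ with $0<\alpha\le1$, then $\Vol(B_r(C(u)\cap E_\Lambda))\le C\Lambda^{2p/\alpha}r^2$. If $A$ is Lipschitz and $0<\int_{B_4}|\nabla u|^2\le4^N\int_{B_1}|\nabla u|^2$, then
\[
\Vol\big(B_r(C(u)\cap B_1)\big)\le C(1+N)^{2p}r^2 .
\]
Here $C$ depends only on $n,\lambda,\alpha$ and the H\"older or Lipschitz constant of $A$.
\end{corollary}

\begin{remark}
We do not determine the best exponent, but it should not be expected to equal $2$. The preprint \cite{OA} announces a smooth metric on $S^4\times S^1$ with eigenfunctions $\varphi_\mu$ whose nodal volume grows faster than $\mu^{1/2+\epsilon_0}$. The harmonic function $\varphi_\mu(x)\varphi_\mu(y)e^{\sqrt{2\mu}\,t}$ has doubling index $O(\sqrt\mu)$ and is singular on $Z(\varphi_\mu)\times Z(\varphi_\mu)\times\R$. So, granting \cite{OA}, no quadratic bound holds for smooth coefficients in dimension $11$. We do not use this below.
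\end{remark}

\subsection{Nodal sets}
\begin{theorem}\label{nodal}
Under the assumptions of Theorem \ref{main}, with larger $p(n)$ and $C(n,\lambda)$,
\[
\Vol\big(B_r(Z(u)\cap E_\Lambda)\big)\le C\Lambda^pr_0^{-1}r\qquad\text{for all }0<r\le1.
\]
\end{theorem}

The nodal estimate in \cite{JW} has a non-explicit constant and assumes Dini mean oscillation. We do not treat mean oscillation conditions here. That paper also gives a nodal set of infinite length for some continuous $A$. The next result locates the threshold.

\begin{theorem}\label{sharp}
Let $\omega>0$ be nondecreasing, with $\omega(0+)=0$, $t^{-1/4}\omega(t)$ nonincreasing and $\int_0^1\omega(t)^2\,dt/t=\infty$. For $n\ge3$ there is a solution of \eqref{eq} such that $A$ has modulus of continuity at most $\omega$, $E_\Lambda=B_1$ for some $\Lambda$, and $\mathcal H^{n-2}(S(u)\cap B_1)=\infty$. For $n\ge2$ there is such a solution with $\mathcal H^{n-1}(Z(u)\cap B_1)=\infty$.
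\end{theorem}

Thus for $\omega(t)=|\log t|^{-a}$ near $0$, the measure estimates hold if and only if $a>1/2$. The same square-Dini condition appears in Carleson's work on quasiconformal maps \cite{Ca}.

\smallskip
We now describe the proof. The induction in \cite{NV,HJ,JW} lowers the frequency by one at each step. Following the idea of Logunov \cite{Lo}, we lower it from $N$ to $(1-\eta)N$ instead. Since there is no room in the dimension, each step must cost only a constant factor. This requires three things.
\begin{itemize}
\item A monotone frequency with errors quadratic in $\omega$ and polynomial in $\Lambda$ (Section 3). We combine Gaussian weights, as in Poon \cite{Po}, with projection onto harmonic polynomials, which is also used in \cite{JW}.
\item Cone splitting with constants independent of $N$ (Section 4). For drops larger than one we use a Carleman estimate, close to the limiting weight $\log|z|$ of \cite{KSU}.
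\item A bound for the squared flatness by the \emph{relative} frequency drop (Section 5). Controlling flatness by the drop of a monotone quantity goes back to \cite{NV2,DMSV}, and our stopping time follows David--Semmes \cite{DS}. The new point is uniformity in $N$. It comes from comparing flatness at scale $\ell$ with the drop at a much larger scale $\ell/d$.
\end{itemize}

\smallskip\noindent\textbf{Notation.} We put $m=n-2$ and $\jz=(1+|\zeta|^2)^{1/2}$. A \emph{plane} is an affine $m$-plane. The constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$ unless stated otherwise.

\section{Preliminaries}
Until the end of Section 6.2 we work in the following setting. We have $n\ge3$, $\Lambda\ge\Lambda_0(n)$ and $\eps=\Lambda^{-q}$, where $q(n)$ and $\Lambda_0(n)$ are large and are chosen last. The equation holds in $B_{4/\eps}$, and $|A-I|\le\eps$ there. We let $\omega$ be the exact modulus of continuity of $A$, which is subadditive, and assume $\Omega(1)\le\eps^2$. Finally, $E\subset C(u)\cap B_1$ is a set such that
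\begin{equation}\label{gdoub}
0<\int_{B_{2\rho}(x)}|\nabla u|^2\le4^\Lambda\int_{B_\rho(x)}|\nabla u|^2\qquad\text{for }x\in E,\ \rho\le \tfrac3{2\eps}.
\end{equation}

\begin{theorem}\label{count}
There is $p=p(n)$ such that for $0<r\le1$ every $r$-separated subset of $E$ has at most $C\Lambda^pr^{-m}$ points.
\end{theorem}

Let $\chi$ be a standard cutoff in $B_{2/\eps}$, equal to $1$ on $B_{1/\eps}$. Let $\bar u$ be the mean of $u$ on $B_{2/\eps}$, and put $\tilde u=\chi(u-\bar u)$ and $U=\nabla\tilde u$. Correcting $\chi A\nabla u$ in the annulus by Bogovskii's operator gives a divergence free field $J$ on $\R^n$. Then $U=\nabla u$ and $J=AU$ in $B_{1/\eps}$, and $\|U\|_{L^2}+\|J\|_{L^2}\lesssim\|\nabla u\|_{L^2(B_{2/\eps})}$.

Let $\gamma_{x,t}(z)=(2\pi t)^{-n/2}e^{-|z-x|^2/2t}$ and define
\[
H(x,t)=\int|U|^2\gamma_{x,t},\qquad F=\log H,\qquad \nu=t\partial_tF,\qquad d\PP_{x,t}=\frac{|U|^2\gamma_{x,t}\,dz}{H(x,t)} .
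\]
Direct computation gives $2\nu(x,t)+n=\int t^{-1}|z-x|^2\,d\PP_{x,t}$ and
\begin{gather}
H(x+v,t)=H(x,t)\int e^{(v\cdot(z-x)-|v|^2/2)/t}\,d\PP_{x,t},\label{tilt}\\
H(y,t)\le(t'/t)^{n/2}e^{|x-y|^2/2(t'-t)}H(x,t')\qquad(t<t').\label{comp}
\end{gather}
We call $(y,t)$ \emph{admissible} if $t\le1$ and $\dist(y,E)^2\le\Lambda t$.

\begin{lemma}\label{basic}
(a) (Semiconvexity.) The function $x\mapsto F(x,t)+|x|^2/2t$ is convex.

(b) (Lipschitz bound.) If $N,a\ge1$ and $\nu(x,\cdot)\le2N$ on $[t/2,2t]$, then $|\nabla F(y,t)|\le C(a)\sqrt{N/t}$ for $|y-x|\le a\sqrt{Nt}$.

(c) If $(y,t)$ is admissible, then
\[
\int e^{|z-y|^2/4t}\,d\PP_{y,t}\le C^\Lambda,\qquad\int_{|z|>1/\eps}(|U|^2+|J|^2)\gamma_{y,2t}\le\eps^2tH(y,t).
\]
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{tilt} and H\"older's inequality. In (b), \eqref{comp} shows that $F(\cdot,t)$ oscillates by at most $C(a)N$ on $B_{2a\sqrt{Nt}}(x)$, and the gradient bound follows from (a).

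For (c), let $\rho=\sqrt{\Lambda t}$, pick $x\in E$ with $|x-y|\le2\rho$, and put $I_0=t^{-n/2}\int_{B_\rho(x)}|U|^2$. Then $H(y,t)\ge C^{-\Lambda}I_0$. Summing over dyadic annuli and using \eqref{gdoub} gives
\[
H(y,2t)\le C^\Lambda I_0\sum_{j\ge0}4^{j\Lambda}e^{-c\Lambda4^j}\le C^\Lambda I_0,
\]
which is the first claim. With $X=1/(\eps^2t)\ge\Lambda^{2q}$, the second integral is at most $e^{-X/16}(CX)^\Lambda I_0\le H(y,t)/X$.
\end{proof}

\section{Harmonic approximation and monotonicity for the frequency}
\subsection{Harmonic approximation}
Write $\gamma=\gamma_{0,1}$, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\gamma)$. We use the standard Hermite calculus. The adjoint of $\partial_j$ is $\partial_j^*=\zeta_j-\partial_j$, and $\cL=\sum\partial_j^*\partial_j=-\Delta+\zeta\cdot\nabla$ has spectrum $\{0,1,2,\dots\}$. Gradients of homogeneous harmonic polynomials of degree $k+1$ form a space $\mathcal H_k$ on which $\cL=k$. Let $\Pi$ be the orthogonal projection onto $\bigoplus_k\mathcal H_k$.

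For an admissible $(y,t)$ we use the \emph{$y$-coordinates} $\zeta=A(y)^{-1/2}(z-y)/\sqrt t$, and put
\[
U_t(\zeta)=A(y)^{1/2}U(z),\qquad h_t=\Pi U_t,\qquad e(t)=\omega(\sqrt t)+\eps\sqrt t .
\]
The Gaussian in these coordinates differs from $\gamma_{y,t}$ by a factor $e^{O(\eps\jz^2)}$. So by Lemma \ref{basic}(c), $\|\jz^jU_t\|\le C_j\Lambda^{j/2}\|U_t\|$ and $\|U_t\|^2\approx H(y,t)$. Moreover, the probability measures $|U_t|^2\gamma/\|U_t\|^2$ and $\PP_{y,t}$ differ by at most $\Lambda^C\eps$ in total variation, even with the weight $\jz^2$.

\begin{lemma}\label{approx}
We have $t\partial_th_t=\frac12(\cL h_t+g_t)$, where
\[
\|g_t\|+\|\jz^{-1}(U_t-h_t)\|\lesssim\Lambda^{3/2}e(t)\|U_t\|,\qquad \|\jz(U_t-h_t)\|\le\Lambda^C\eps^{1/2}\|U_t\| .
\]
\end{lemma}
\begin{proof}
Let $\tilde u_t(\zeta)=t^{-1/2}\tilde u(z)$. Then $U_t=\nabla\tilde u_t$ and $\Delta\tilde u_t=\dv f$, where $f=A(y)^{-1/2}(A(y)U-J)$. For $|z|<1/\eps$ we have $|f|\lesssim\jz\omega(\sqrt t)|U_t|$. Together with Lemma \ref{basic}(c) this gives
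\begin{equation}\label{fsmall}
\|\jz^2f\|\lesssim\Lambda^{3/2}e(t)\|U_t\| .
\end{equation}

Let $v$ be $\tilde u_t$ minus its projection onto harmonic functions, so that $\nabla v=U_t-h_t$. Denote the eigencomponents for $\cL$ by $v_k,f_k$. Then $v_0=v_1=0$ and $\|\Delta v_k\|=\|\dv f_{k-1}\|\lesssim\sqrt k\|f_{k-1}\|$. Since $[\Delta,\Delta^*]=4\cL+2n$ and $v_k\perp\ker\Delta$, we also have $\|\Delta v_k\|^2\ge2k\|v_k\|^2$. Hence $\|v\|\lesssim\|f\|$. Caccioppoli's inequality with the weight $\jz^{-2}\gamma$ now gives $\|\jz^{-1}\nabla v\|\lesssim\|f\|$.

For a harmonic polynomial field $\phi$, Caccioppoli's inequality gives $\|\jz^a\nabla\phi\|\le C_a\|\jz^{a+1}\phi\|$ for all real $a$. As $\cL\phi=\zeta\cdot\nabla\phi$ is again harmonic, $\|\jz^{-2j}\cL^j\phi\|\le C_j\|\phi\|$. By duality, $\|\cL^jh_t\|\le C_j\|\jz^{2j}U_t\|$. Therefore
\[
\|\jz^4h_t\|\lesssim\|(1+\cL)^2h_t\|\lesssim\Lambda^2\|U_t\|.
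\]
Interpolating between the weights $\jz^{-1}$ and $\jz^3$ proves the last estimate of the lemma.

Finally, $2t\partial_tU_t=\zeta\cdot\nabla U_t=\cL U_t+\nabla\dv f$ as distributions. So for polynomial $\phi\in\bigoplus\mathcal H_k$, which is divergence free,
\[
|\langle g_t,\phi\rangle|=|\langle f,(\zeta-\nabla)(\zeta\cdot\phi)\rangle|\lesssim\|\jz^2f\|\,\|\phi\|.
\]
We conclude by \eqref{fsmall}.
\end{proof}

\subsection{Monotonicity formula}
Define $\tilde\nu=\langle\cL h_t,h_t\rangle/\|h_t\|^2$ and $\Var=\|(\cL-\tilde\nu)h_t\|^2/\|h_t\|^2$. These are the mean and the variance of a probability distribution on the nonnegative integers. Hence $\Var\ge\dist(\tilde\nu,\mathbb Z)^2$, and $\Var\ge\tilde\nu/2$ if $\tilde\nu\le1/2$. Put
\[
\cN(y,t)=\tilde\nu+\Lambda^8\int_0^te(s)^2\,\frac{ds}s,\qquad W(y,t)=\Var+\Lambda^8e(t)^2 .
\]

\begin{theorem}\label{mono}
At admissible points,
\[
t\partial_t\cN\ge\tfrac12W,\qquad |\cN-\nu|+|\cN-\tilde\nu|\le\kappa:=\Lambda^C\eps^{1/2},\qquad\cN\lesssim\Lambda .
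\]
\end{theorem}
\begin{proof}
By Lemma \ref{approx},
\[
t\partial_t\tilde\nu=\Var+\frac{\langle g_t,(\cL-\tilde\nu)h_t\rangle}{\|h_t\|^2}\ge\tfrac12\Var-C\Lambda^3e(t)^2 .
\]
Integration by parts gives $2\tilde\nu+n=\||\zeta|h_t\|^2/\|h_t\|^2$. Comparing with the formula for $\nu$ and using Lemmas \ref{approx} and \ref{basic}(c) gives the other claims.
\end{proof}

By the choice of $q$, we may assume that $\kappa$ is smaller than any fixed power of $1/\Lambda$.

\begin{corollary}\label{order}
For $x\in E$ we have $\cN(x,t)\ge1$ for all $t\le1$. If $\int_0\omega\,dt/t<\infty$, then a point $x\in B_1$ satisfying \eqref{gdoub} lies in $C(u)$ if and only if $\nabla u(x)=0$.
\end{corollary}
\begin{proof}
The proofs above use only \eqref{gdoub} at $x$. Since $\int_0\Var\,dt/t<\infty$, the limit $k=\cN(x,0+)$ is an integer. Also $t\partial_t\log\|h_t\|^2=\tilde\nu+O(\Lambda^{3/2}e(t))$, so $H(x,t)=t^{k+o(1)}$. By Caccioppoli's inequality and local boundedness, $x\in C(u)$ if and only if $k\ge1$.

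In the Dini case $u$ is $C^1$, see for instance \cite{DK}. If $k=0$, then both $\tilde\nu\le2\Var$ and $e$ are integrable against $dt/t$ near $0$. So $\|h_t\|$ has a positive limit, and $\nabla u(x)\ne0$.
\end{proof}

\section{Quantitative cone splitting principle}
Throughout this section $1\le N\lesssim\Lambda$.

\subsection{Drops smaller than one}
\begin{lemma}\label{fine}
Let $a\ge1$, $t\le1/2$ and $x_0,\dots,x_j\in E$. Assume that $N/2\le\cN(x_i,t)\le\cN(x_i,2t)\le N$ for all $i$, and that $W:=\sum_iW(x_i,t)\le c(a)$. The following hold with constants depending on $a$.

(i) If $j=n-1$ and $|x_i-x_0|\le a\sqrt t$, then all the points lie within $C\sqrt{Wt/N}$ of a plane.

(ii) Let $j=n-2$, and let the matrix with columns $\sqrt{N/t}\,(x_i-x_0)$, $1\le i\le j$, have singular values in $[1/a,a]$. Split the $x_0$-coordinates orthogonally as $\zeta=(\zeta',w)\in\R^m\times\mathbb C$, so that every $x_i$ lies in $\{w=0\}$. Let $k$ be the integer nearest to $\cN(x_0,t)$. Then for some $b\ge0$,
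\[
\big\||U_t|-b|w|^k\big\|\lesssim(\sqrt{NW}+\kappa)\|U_t\| .
\]
\end{lemma}
\begin{proof}
We may assume $H(x_i,t)\lesssim H(x_0,t)$: in (i) by relabeling, and in (ii) by the Lipschitz bound. Work in the $x_0$-coordinates with $\|U_t\|=1$, and let $v_i$ be the coordinates of $x_i$. Let $h_i$ be the approximation from Lemma \ref{approx} at $(x_i,t)$, written as a gradient in these coordinates, and put $h=h_0$. Let $k_i$ be the integer nearest to $\cN(x_i,t)$. Then $k=k_0\approx N$.

For a large $L=L(a)$ put
\[
\cR=\{|\zeta|^2\le LN,\ |\zeta\cdot v_i|\le L\text{ for all }i\}.
\]
On $3\cR$ the Gaussians belonging to the different $x_i$ are comparable. So $\|h_i-h\|_{3\cR}\lesssim\Lambda^2e(t)$ by Lemma \ref{approx}. The field $h_i$ solves a constant coefficient equation with matrix $I+O(e(t))$, and $\|\nabla h\|^2\lesssim N$. Caccioppoli's inequality on balls of radius $cN^{-1/2}$ therefore gives
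\[
N\|h_i-h\|_{2\cR}+\|\jz\nabla(h_i-h)\|_{2\cR}\lesssim\Lambda^3e(t)\le\sqrt W.
\]
By the definition of $\Var$, we have $\|(\zeta-v_i)\cdot\nabla h_i-k_ih_i\|_{2\cR}\lesssim\sqrt W$. Subtracting the cases $i$ and $0$,
\begin{equation}\label{euler}
\|\partial_{v_i}h-(k-k_i)h\|_{2\cR}\lesssim\sqrt W .
\end{equation}

Write $h=h^++h^-$, where $h^+$ has the parity of $k$. Then $\|h^-\|\lesssim\sqrt W$. The set $\{|\zeta|^2>LN\}$ has small mass for $|U_t|^2\gamma$ by Markov's inequality. So does $\{\zeta\cdot v_i>L\}$, by \eqref{tilt} and $H(x_i,t)\lesssim H(x_0,t)$. Since $|h^+|$ is even and $\|U_t-h^+\|$ is small, we obtain $\|h^+\|_\cR^2\ge1/2$.

Test \eqref{euler} against $\chi h$, where $\chi$ is a cutoff for $\cR$ in $2\cR$ with $|\nabla\chi|\lesssim1$. We have
\[
2\langle\partial_{v_i}h,\chi h\rangle=\int(\chi\,\zeta\cdot v_i-\partial_{v_i}\chi)|h|^2\gamma=O(1),
\]
so $|k-k_i|\lesssim1$. Taking the part of \eqref{euler} with the parity of $k-1$ then gives
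\begin{equation}\label{inv}
\|\partial_{v_i}h^+\|_\cR\lesssim\sqrt W .
\end{equation}

(i) Let $s$ be the least singular value of $(v_1,\dots,v_{n-1})$. The matrix $\nabla h^+$ is symmetric and trace free, so it is controlled by its restriction to any hyperplane. Thus $s|\nabla h^+|\lesssim\sum_i|\partial_{v_i}h^+|$ pointwise. On the other hand,
\[
\sqrt N\|\nabla h^+\|_\cR\gtrsim\|\zeta\cdot\nabla h^+\|_\cR\ge k/2-C\sqrt W\gtrsim N.
\]
Hence $s\lesssim\sqrt{W/N}$.

(ii) Here $\cR=\{|\zeta|^2\le LN\}$. Let $P$ be the component of $h$ in $\mathcal H_k$. Then $\|h-P\|\lesssim\sqrt W$ and $\|\nabla(h^+-P)\|\lesssim\sqrt{NW}$. The homogeneous harmonic field $\partial_{v_i}P$ has at least half of its mass in $\cR$, by Markov's inequality. So \eqref{inv} gives $\|\nabla'P\|\lesssim\sqrt{NW}$.

Put $\Phi=(P_1,\dots,P_m,P_{n-1}-iP_n)$. Since $\nabla P$ is symmetric and trace free, $|\partial_{\bar w}\Phi|\lesssim|\nabla'P|$. The operator $\sum_{l\le m}\partial_l^*\partial_l+2\partial_{\bar w}^*\partial_{\bar w}$ commutes with $\cL$ and has integer spectrum. Its kernel in $\{\cL=k\}$ is spanned by $w^k$. Hence $\|\Phi-\mathbf b\,w^k\|\lesssim\sqrt{NW}$ for a constant vector $\mathbf b$. Since $|\Phi|=|P|$, this proves (ii).
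\end{proof}

\subsection{Drops larger than one}
We begin with a Carleman estimate, proved by H\"ormander's commutator method.

\begin{lemma}\label{carl}
Suppose that on an open set $|\nabla\psi|\approx N$ and $|\nabla^j\psi|\lesssim N$ for $1\le j\le4$. Suppose also that the trace of $\nabla^2\psi$ on every two-dimensional subspace containing $\nabla\psi$ is at most $-\tau$, where $C\le\tau\le N$. Then for smooth $g$ with compact support in that set,
\[
\tau N^2\int g^2e^{-2\psi}\lesssim\int(\Delta g)^2e^{-2\psi}.
\]
\end{lemma}
\begin{proof}
With $v=e^{-\psi}g$ we have $e^{-\psi}\Delta g=\mathsf Sv+\mathsf Av$, where $\mathsf S=\Delta+|\nabla\psi|^2$ and $\mathsf A=2\nabla\psi\cdot\nabla+\Delta\psi$. Put $\mathbf e=\nabla\psi/|\nabla\psi|$ and $\phi=-2\nabla^2\psi(\mathbf e,\mathbf e)-\tau$. Integration by parts gives
\begin{align*}
2\textstyle\int\mathsf Sv\,\mathsf Av&=\textstyle\int-4\nabla^2\psi(\nabla v,\nabla v)-4\nabla^2\psi(\nabla\psi,\nabla\psi)v^2+(\Delta^2\psi)v^2,\\
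\textstyle\int(\mathsf Sv)^2&\ge\textstyle\int-2\phi v\,\mathsf Sv-\phi^2v^2=\int2\phi(|\nabla v|^2-|\nabla\psi|^2v^2)-(\Delta\phi+\phi^2)v^2,\\
\textstyle\int(\mathsf Av)^2&\ge\textstyle\int2(\nabla\psi\cdot\nabla v)^2-(\Delta\psi)^2v^2 .
\end{align*}
Add these three relations. The coefficient of $v^2$ is $2\tau|\nabla\psi|^2-O(N^2)$. Writing $\nabla v=\xi_1\mathbf e+\xi_2$ with $\xi_2\perp\mathbf e$, the gradient terms are at least $2\tau|\xi_2|^2-CN|\xi_1||\xi_2|+cN^2\xi_1^2\ge0$.
\end{proof}

Let $I(R)=[e^{-10}R^2/N,\,e^{10}R^2/N]$. The next proposition says that if $F$ is almost homogeneous at $x$ and almost does not grow along an $m$-dimensional subspace, then $|U|^2$ has mass near every point of the normal circle.

\begin{proposition}\label{circle}
There is $\theta_0(n)>0$ such that the following holds for $0<\theta\le\theta_0$. Let $V$ be an $m$-dimensional subspace, and let $S\ge1$, $S'\ge0$, $\delta>0$. Assume that $(x,t)$ is admissible for $t\in I(R)$, and that:
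\begin{enumerate}
\item[(H1)] for some $F_0$ and $\nu_0\in[N/2,N]$, $|F(x,t)-F_0-\nu_0\log t|\le S$ for $t\in I(R)$;
\item[(H2)] $F(x+v,t)\le F(x,t)+S'$ for $t\in I(R)$ and $v\in V$ with $|v|=\delta R$;
\item[(H3)] $S+S'+N\delta^2\le\theta^6N\delta$.
\end{enumerate}
Then for each $z_0\in x+V^\perp$ with $|z_0-x|=R$ there is $t\in I(R)$ such that
\begin{equation}\label{mass}
\PP_{x,t}(B_{\theta R}(z_0))\ge e^{-S/\theta^2}.
\end{equation}
Consequently, for each $v\perp V$ with $|v|\le R/4$ there is $t\in I(R)$ such that
\begin{equation}\label{growth}
F(x+v,t)-F(x,t)\ge cN|v|/R-S/\theta^2 .
\end{equation}
\end{proposition}
\begin{proof}
Estimate \eqref{growth} follows from \eqref{mass} and \eqref{tilt}, with $z_0-x=Rv/|v|$. To prove \eqref{mass}, normalize $x=0$ and $R=1$, and write $z=(z',w)\in V\times\mathbb C$ with $z_0=(0,1)$. By (H3), $\delta\le\theta^6$ and $1\le S\le\theta^{12}N$. By (H2), \eqref{tilt} and Markov's inequality,
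\[
\PP_{0,t}(|z'|\ge\theta^3)\le2ne^{S'-c\theta^3N\delta}\le e^{-S/\theta^2}\qquad(t\in I(1)).
\]
Suppose that \eqref{mass} fails for every $t\in I(1)$.

\textbf{Step 1: Passing to a power weight.} We have $\int_0^\infty t^{-\nu_0}\gamma_{0,t}(z)\,dt/t=c_{\nu_0}|z|^{-2\nu_0-n}$. For $|\log|z||\le4$, at least half of this integral comes from $I(1)$, since $N$ is large. Put $d\mathfrak m=c_{\nu_0}e^{-F_0}|U|^2|z|^{-2\nu_0-n}dz$. By (H1), every Borel set $Y\subset\{|\log|z||\le4\}$ satisfies
\[
\mathfrak m(Y)\lesssim e^S\sup_{t\in I(1)}\PP_{0,t}(Y).
\]
For $1\le2\nu_0t\le1.1$, Markov's inequality with the functions $e^{|z|^2/4t}$ and $e^{-|z|^2/2t}$, together with (H1), gives
\[
\PP_{0,t}(|z|>e)\lesssim e^{2S}2^{\nu_0}e^{-e^2/4t},\qquad \PP_{0,t}(|z|<1/e)\lesssim e^{2S}2^{-\nu_0}e^{1/(2e^2t)} .
\]
Both are at most $e^{-cN}$. Hence $\mathfrak m(|\log|z||\le1)\gtrsim e^{-S}$.

\textbf{Step 2: A barrier.} Let $\tau=S/\theta$ and
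\begin{gather*}
\cR=\{|z'|<2\theta^3,\ |\log|w||<3,\ |w-1|>\tfrac\theta4\},\qquad \cR'=\{|z'|<\theta^3,\ |\log|w||<\tfrac52,\ |w-1|>\tfrac\theta2\},\\
b_0=\log|w-1|-\tfrac12\log|w|-10^{-4}|w|^2,\qquad b=b_0-\theta^{-5/2}|z'|^2,\qquad\psi=(\nu_0+\tfrac n2)\log|z|+\tau b .
\end{gather*}
In $\cR$ we have $|b|\lesssim\log(1/\theta)$. Also $b\le0.82$ where $|\log|z||\le1$, and $b\ge1.1$ where $|\log|w||\ge5/2$.

We check the hypotheses of Lemma \ref{carl} in $\cR$. The derivative bounds follow from $\tau\le\theta^{11}N$. The direction of $\nabla\psi$ is within $C\tau/(\theta N)$ of $z/|z|$. So on a two-dimensional subspace containing $\nabla\psi$, the first term of $\psi$ contributes at most $C\tau^2/(\theta^2N)\le\theta\tau$ to the trace.

The direction of $\nabla\psi$ is also within $C\theta^3$ of $(0,w/|w|)$. Since $|\nabla^2b|\lesssim\theta^{-5/2}$, up to an error $C\theta^{1/2}$ we may compute the trace of $\nabla^2b$ on a subspace containing $(0,w/|w|)$. As $|\nabla^2b_0|\lesssim\theta^{-2}\ll\theta^{-5/2}$, this trace is at most $\Delta_wb_0=-4\cdot10^{-4}$. So Lemma \ref{carl} applies, with $10^{-4}\tau$ in place of $\tau$.

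\textbf{Step 3: Conclusion.} Let $U_*$ be the radial mollification of $U$ at scale $1/N$. Mollification fixes harmonic functions. So comparison with the harmonic replacement of $u$ shows, for each ball $B$ of radius $1/N$, that
\begin{gather*}
\|U-U_*\|_{L^2(B)}+N^{-2}\|\Delta U_*\|_{L^2(B)}\lesssim\eps\|U\|_{L^2(2B)},\\
\|U_*\|_{L^2(B)}+N^{-1}\|\nabla U_*\|_{L^2(B)}\lesssim\|U\|_{L^2(2B)} .
\end{gather*}
The weight $e^{-2\psi}$ is comparable to a constant on such balls. Apply Lemma \ref{carl} to $\chi U_*$, where $\chi$ is a cutoff for $\cR'$ in $\cR$ whose gradient is supported at distance $\gtrsim\theta^3$ from both boundaries. Since $\eps N\le1$, the error terms are absorbed, and
\[
\int_{\cR'}e^{-2\tau b}\,d\mathfrak m\lesssim\theta^{-12}\int_{\cR\setminus\cR'}e^{-2\tau b}\,d\mathfrak m .
\]
The set $\cR\setminus\cR'$ is covered by $\{|z'|\ge\theta^3\}$, $B_\theta(z_0)$ and $\{|\log|w||\ge5/2\}$. By Step 1, within $\{|\log|z||\le4\}$ the first two have $\mathfrak m$-measure $\lesssim e^{S-S/\theta^2}$. Therefore
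\[
e^{-S-1.64\tau}\lesssim\theta^{-12}e^S\big(e^{-2.2\tau}+e^{-S/\theta^2+C\tau\log(1/\theta)}\big).
\]
As $\tau=S/\theta$ and $S\ge1$, this is false for small $\theta$.
\end{proof}

\subsection{Flatness of the pinched set}
Let $0<\eta<1/2$, $K\ge1$, $\rho\le1/K$ and $T=K^2\rho^2/N$. We say that $x\in E$ is \emph{active at scale} $\ell\le4\rho$ if
\[
(1-\eta)N\le\cN(x,\ell^2/N)\qquad\text{and}\qquad\cN(x,T)\le N .
\]
Such a point is active at all larger scales.

\begin{lemma}\label{flat}
Given $a\ge1$ and $\beta>0$, there are $\eta$ and $K$, depending only on $n,a,\beta$, such that the points active at scale $\ell$ in any ball of radius $a\ell$ lie within $\beta\ell$ of a plane.
\end{lemma}
\begin{proof}
Otherwise a greedy choice gives active points $x_0,\dots,x_{n-1}$ whose convex hull contains an $(n-1)$-dimensional disc of radius $\beta'\ell$ about the barycenter $x_*$, where $\beta'=\beta'(n,a,\beta)$. Choose $d$ small in terms of $a,\beta'$. Then choose $\eta\ll d^2$ and $K\gg d^{-2}$. Constants in this proof may depend on $a$.

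If $N\le d^{-2}$, Theorem \ref{mono} gives $t\in[\ell^2,2\ell^2]$ with $\sum_iW(x_i,t)\lesssim\eta N$. This contradicts Lemma \ref{fine}(i).

Let $N>d^{-2}$ and $R=\ell/d$. Let $x$ be a vertex, let $y$ be a vertex or $x_*$, and put $f(t)=F(y,t)-F(x,t)$. By Theorem \ref{mono}, $tf'(t)$ is nondecreasing up to an error $2\eta N$ for $\min I(R)\le t\le T$. For $t\in I(R)$ and $t'=t/d^2$, the Lipschitz bound gives $|f(t')|+|f(et')|\lesssim Nd^2$. Hence
\[
f(t)\ge f(t')-\log(t'/t)\big(f(et')-f(t')+2\eta N\big)\ge-CNd^2\log(1/d).
\]
Put $S=CNd^2\log(1/d)$ with $C$ large. It follows that $F(\cdot,t)$ is constant up to $S/10$ on the vertices, and is no more than $S/10$ smaller at $x_*$. By semiconvexity, $F(\cdot,t)\le F(x_*,t)+S$ on the whole simplex, and (H1) holds at $x_*$.

Apply Proposition \ref{circle} at $x_*$ with $\theta=\theta_0$, $\delta=\beta'd$ and any $V$ parallel to the disc. Take $v\perp V$ parallel to the disc with $|v|=\beta'\ell$. Then \eqref{growth} gives $N\beta'd\lesssim Nd^2\log(1/d)$, a contradiction.
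\end{proof}

\section{Stopping time decomposition and the flatness estimate}
Fix $0<r\le1/K$. For $N\ge1$, let $M(N)$ be the supremum of $(r/\rho)^m\#X$ over all $\rho\in[r,1/K]$ and all $r$-separated sets $X\subset E$ that lie in a ball of radius $\rho$ and satisfy $\cN(x,K^2\rho^2/N)\le N$ for $x\in X$. Put $M(N)=0$ for $N<1$, in agreement with Corollary \ref{order}. We will show that the finite number
\[
M_*=\sup_{1\le N\le C\Lambda}N^{-p}M(N)
\]
is bounded in terms of $n$. The constants below are chosen in the order
\[
c_0,\quad\tau_0,\quad k,\quad\alpha,\quad d_0,\quad\beta_1,\quad(\eta,K),\quad p,
\]
and in the end all depend only on $n$. Implicit constants may depend on the first five, but never on $\beta_1,\eta,K,p$.

Suppose that $M_*$ is very large compared with these constants. Choose $N$ with $M:=M(N)\ge M_*N^p/2$, and $X,\rho$ with $(r/\rho)^m\#X\ge M/2$. We measure lengths in units of $4\rho$, so $T=K^2/(16N)$. The measure $\mu=r^m\sum_{x\in X}\delta_x$ satisfies
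\begin{equation}\label{dens}
\mu(X)\ge c(n)M,\qquad\mu(B_\ell(z))\le M\ell^m\quad(\ell\ge r).
\end{equation}
Let $B$ be a ball of radius $\lesssim\ell$, where $\ell\le1$, and let $r\le\rho'\le\ell/K$. Cover $B$ by balls of radius $\rho'$ and use $M(N')\le2M(N'/N)^p$ for $N'\le N$. For every $N'>0$ we get
\begin{equation}\label{low}
\mu\{x\in B:\cN(x,K^2\rho'^2/N')\le N'\}\lesssim(\ell/\rho')^2(N'/N)^pM\ell^m .
\end{equation}
Taking $N'=(1-\eta)N$ and $\rho'=\ell/2K\ge r$ gives
\begin{equation}\label{inactive}
\mu\{x\in B:x\text{ is not active at scale }\ell\}\lesssim K^2(1-\eta)^pM\ell^m .
\end{equation}

\subsection{The decomposition}
We first introduce a quantity that collects the frequency drops at all larger scales. For $x\in X$ let $\bar\cN(x,t)=\max\{(1-\eta)N,\cN(x,\min(t,T))\}$. Let $N\,G(x,R)$ be the increase of $\bar\cN(x,\cdot)$ over $I(R)$, and put
\[
\Psi(x,\ell)=\frac{\bar\cN(x,8\ell^2)-\bar\cN(x,\ell^2)}N+\sup\Big\{d\sqrt{G(x,\ell/d)}:0<d\le1,\ G(x,\ell/d)>d^2\Big\},
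\]
with $\sup\emptyset=0$. Then
\begin{equation}\label{psi}
G(x,\ell/d)\le d^2+\Psi(x,\ell)^2/d^2\quad(0<d\le1),\qquad\sum_{\ell\text{ dyadic}}\Psi(x,\ell)\lesssim\eta .
\end{equation}
To see the second bound, group the terms by the dyadic size of $R=\ell/d$. The sum of $d\sqrt G$ over dyadic $d\lesssim\sqrt G$ is $\lesssim G$. The sum over dyadic $R$ of $\sup_{[R,2R]}G(x,\cdot)$ is $\lesssim\eta$ by monotonicity.

By Lemma \ref{flat} we can choose coordinates $x=(x',x'')\in\R^m\times\R^2$ so that $X\subset B_1$ and the points of $X$ active at scale $1$ lie within $\beta_1$ of $\R^m\times\{0\}$. We consider half-open dyadic cubes $Q\subset\R^m$. The cubes of generation $j\ge0$ have side $\ell(Q)=2^{-j}$, and $Q^+$ is the parent of $Q$. Two cubes of one generation are \emph{neighbors} if their closures meet; this includes equality.

We define \emph{good} cubes by induction. Each good cube carries a plane $L_Q$, the graph of an affine map $a_Q:\R^m\to\R^2$. All cubes of generation $0$ are good, with $a_Q=0$. Let $Q$ have generation $j\ge1$ and side $\ell$.
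\begin{itemize}
\item $Q$ is \emph{admitted} if all neighbors of $Q^+$ are good. We then let $B_Q$ be the ball of radius $10\sqrt n\,\ell$ centered at the point of $L_{Q^+}$ above the center of $Q$.
\item An admitted $Q$ is \emph{heavy} if $\mu(B_Q)\ge c_0M\ell^m$. Heavy cubes receive a plane $L_Q$, as explained below.
\item $Q$ is \emph{good} if it is heavy and $|\nabla a_Q|\le1/10$. It is \emph{stopped} if it is admitted but not good.
\end{itemize}
Stopped cubes are disjoint. Since $X$ is $r$-separated, induction shows that heavy cubes have $\ell\gtrsim\sqrt M\,r$. So there are finitely many of them, and the restrictions involving $r$ in \eqref{dens}--\eqref{inactive} are met whenever we use these estimates.

Let $Q$ be heavy. By \eqref{inactive} with $p$ large and Markov's inequality, half of the mass of $B_Q$ consists of points $x$ that are active at scale $\ell$ and satisfy
\begin{equation}\label{cheb}
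\Psi(x,\ell)\le\frac4{\mu(B_Q)}\int_{B_Q}\Psi(\cdot,\ell)\,d\mu .
\end{equation}
By \eqref{dens}, the $\tau_0\ell$-neighborhood of an affine subspace of dimension less than $m$ has mass at most $C(n)\tau_0M\ell^m$ in $B_Q$. So if $\tau_0\ll c_0$, we can choose a set $Y_Q$ of $m+1$ such points, each at distance at least $\tau_0\ell$ from the affine span of the previous ones. Let $L_Q$ be their affine span, and put $\Psi(Q)=\max_{Y_Q}\Psi(\cdot,\ell)$.

We will often use the following consequence of this choice. If $Y_Q$ lies within $\beta\ell$ of a plane, then that plane makes an angle $\lesssim\beta$ with $L_Q$ and is within $C\beta\ell$ of it near $B_Q$. Define
\[
\beta(Q)=\ell^{-1}\max\Big\{\sup_{2Q}|a_Q-a_{Q'}|:Q'\text{ a neighbor of }Q^+\Big\}.
\]
By Lemma \ref{flat} and induction on the generation, we can choose $\eta$ and $K$ so that the following holds, for any given dimensional constant $C_2$.
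\begin{itemize}
\item[(F)] If $Q$ is heavy, then the points active at scale $\ell$ within $C_2\ell$ of $B_Q$ lie within $\beta_1\ell$ of $L_Q$. Moreover, $L_Q$ is a graph and $\beta(Q)\lesssim\beta_1$.
\end{itemize}
Passing to ancestors, we get $|a_Q-a_{Q'}|\lesssim\beta_1\ell(Q')$ on $Q$ whenever $Q,Q'$ are good, $\ell(Q)\le\ell(Q')$ and $\dist(Q,Q')\lesssim\ell(Q')$.

Let $C_3$ be a large dimensional constant. A cube $Q$ of generation $\ge1$ is \emph{interior} if all cubes of its generation within distance $C_3\ell(Q)$ are good. Cubes of generation $0$ are not interior. For heavy $Q$, let $Q_i$ be its ancestor of side $\ell_i=2^i\ell(Q)$. Let $D(Q)$ be the least $i\ge0$ such that $Q_i$ is not interior.

For $i<D(Q)$, consider the cubes $Q'$ of side $\ell_i$ within $C_3\ell_i$ of $Q_i$. Let $Z_i$ be the union of their sets $Y_{Q'}$, and let $\Psi_i$ be the largest of the numbers $\Psi(Q')$. With a small $\alpha>0$ to be fixed below, put
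\[
d(Q)^2=2^{-\alpha D(Q)}+\sum_{i<D(Q)}2^{-\alpha i}\Psi_i .
\]

\begin{lemma}\label{pack}
Summing over heavy cubes, $\sum d(Q)^2|Q|\lesssim1$ and $\sum\min\{\beta_1,d(Q)\}^2|Q|\lesssim\eta+\beta_1$.
\end{lemma}
\begin{proof}
The balls $B_Q$ of one generation have bounded overlap. So \eqref{cheb}, \eqref{psi} and \eqref{dens} give $\sum\Psi(Q)|Q|\lesssim\eta$. Hence the terms $\Psi_i$ contribute $\lesssim\eta$ to both sums.

Let $Q$ be heavy and not interior. Some cube $Q'$ of its generation within $C_3\ell(Q)$ is not good. A bounded number of generations higher, the ancestors of $Q$ and $Q'$ are neighbors, and then both are good. So near $Q$ there is a maximal non-good cube of comparable size. Maximal non-good cubes are disjoint, and the relevant ones lie in a fixed ball. Thus the non-interior heavy cubes have total measure $\lesssim1$.

It follows that $\sum_{D(Q)=D}|Q|\lesssim1$ for each $D$. Now sum over $D$, using $\min\{\beta_1^2,2^{-\alpha D}\}\le\beta_12^{-\alpha D/2}$.
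\end{proof}

\subsection{The flatness estimate}
\begin{proposition}\label{key}
Let $Q$ be heavy. Then $\beta(Q)\lesssim d(Q)$. Moreover, suppose that $\max\{d(Q),N^{-1/2}\}\le d\le d_0$. Then (H1) and (H2) hold at each $x\in Y_Q$, with $R=\ell(Q)/d$, $\delta=d$, $V$ parallel to $L_Q$, and $S=S'=CNd^2$.
\end{proposition}
\begin{proof}
First let $\max\{d(Q),N^{-1/2}\}\le d\le d_0$. Put $D=D(Q)$ and $R_i=\ell_i/d$. Since $2^{-\alpha D}\le d^2$, the number $D$ is large. We will only use levels $i\le D/2+O(k)$. For these, $R_i\lesssim2^{i-D+\alpha D/2}$ is small, so $I(R_i)\subset(0,T/2]$.

If $C_3$ is large, $Z_i$ contains the vertices of an $m$-simplex $\Sigma_i$ with diameter and inradius $\approx C_3\ell_i$, whose projection to $\R^m$ contains a ball of radius $cC_3\ell_i$ about $Q_i$. Let $L^i$ be the plane of $\Sigma_{i+i_0}$, where $i_0=i_0(n)$ is large. Let $x^*$ be the orthogonal projection of $x\in Z_i\cup Z_{i+1}$ to $L^i$. Then the disc of radius $C_3\ell_i$ in $L^i$ about $x^*$ lies in $\Sigma_{i+i_0}$. Put $X_i=Z_i\cup\dots\cup Z_{i+i_0}$ and
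\[
b_i=\frac1{\ell_i}\max_{x\in Z_i\cup Z_{i+1}}\dist(x,L^i),\qquad O_i=\frac1N\sup_{t\in I(R_i)}\osc_{X_i}F(\cdot,t).
\]
By (F), $b_i\lesssim\beta_1$. By the Lipschitz bound, $O_i\lesssim d$. Near $B_{Q_i}$, the planes $L_{Q_i}$, $L_{Q_{i+1}}$ and $L^i$ are within $Cb_i\ell_i$ of each other, and $\beta(Q)\lesssim b_0$.

In Steps 1 and 2, dependence on $k$ is shown explicitly. Put $\epsilon_i=4^{\alpha i}d^2$. Since $\Psi_l\le2^{\alpha l}d^2$, \eqref{psi} gives
\begin{equation}\label{drop}
G(x,R)\le C_k\epsilon_i\qquad\text{for }x\in X_i,\ R_i\le R\le R_{i+k}.
\end{equation}
As $Nd^2\ge1\ge\kappa$, (H1) holds at these points and radii with $S=C_kN\epsilon_i$.

\textbf{Step 1: Oscillation controls flatness.} We claim that
\begin{equation}\label{step1}
d\,b_i\lesssim O_i+C_k\epsilon_i .
\end{equation}
We may assume that the right side is at most a small multiple of $d$. Let $x\in Z_i\cup Z_{i+1}$. By semiconvexity,
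\begin{equation}\label{upper}
F(\cdot,t)\le F(x,t)+N(O_i+Cd^2)\quad\text{on }\Sigma_{i+i_0},\qquad t\in I(R_i).
\end{equation}
Together with the Lipschitz bound, this gives (H2) at $x$, with $V$ parallel to $L^i$, $\delta=d$ and $S'=CN(O_i+d^2+db_i)$. Since $b_i\lesssim\beta_1$ is small, (H3) holds with $\theta=\theta_0$. Apply \eqref{growth} with $v=x^*-x$ and compare with \eqref{upper} at $x^*$. This proves \eqref{step1}.

\textbf{Step 2: Decay of the oscillation.} Let $i'=i+k$, $t\in I(R_{i'})$ and
\[
\Theta=O_{i'}+d^2+d\sum_{l=i}^{i'+i_0}b_l .
\]
Fix $x_1\in Y_{Q_{i'}}$. On the disc of radius $C_3\ell_{i'}$ about $x_1^*$ in $L^{i'}$, we have $F(\cdot,t)\le F(x_1,t)+CN\Theta$ by \eqref{upper}. At its center, $F(\cdot,t)\ge F(x_1,t)-CN\Theta$ by the Lipschitz bound. Reflecting through the center and using semiconvexity, we get $|F(\cdot,t)-F(x_1,t)|\lesssim N\Theta$ on the whole disc.

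Let $x,y\in X_i$ and consider the segment $\{x+s(y-x):|s|\le c2^k\}$. Both points lie within $C\ell_i\sum b_l$ of $L_{Q_i}$. Comparing consecutive planes, the segment lies within $C\ell_{i'}\sum b_l$ of the disc. By the Lipschitz bound, $F(\cdot,t)$ oscillates by $\lesssim N\Theta$ on the segment. A convex function on $[-c2^k,c2^k]$ changes between $0$ and $1$ by at most $C2^{-k}$ times its oscillation. So by semiconvexity, $f(t)=F(y,t)-F(x,t)$ satisfies
\[
|f|\lesssim2^{-k}N\Theta\qquad\text{on }I(R_{i'}).
\]

By \eqref{drop} and Theorem \ref{mono}, $tf'(t)$ oscillates by at most $C_kN\epsilon_i$ for $\min I(R_i)\le t\le\max I(R_{i'})$. Extrapolating linearly in $\log t$, we obtain $O_i\lesssim k2^{-k}\Theta+C_k\epsilon_i$. With \eqref{step1},
\[
O_i\le Ck^22^{-k}\max_{i\le l\le i+k+i_0}O_l+C_k\epsilon_i .
\]
Fix $k$ with $Ck^22^{-k}\le1/4$, and then $\alpha\le1/10$ with $8^{\alpha(k+i_0)}\le2$. Let $O=\max_{i\le D/2}8^{-\alpha i}O_i$. Using $O_l\lesssim d$ for $l>D/2$, we find
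\[
O\le O/2+Cd^2+C8^{-\alpha D/2}d .
\]
Since $2^{-\alpha D}\le d^2$, we conclude that $O_0\lesssim d^2$. Then $\beta(Q)\lesssim b_0\lesssim d$ by \eqref{step1}. Now (H1) follows from \eqref{drop}, and (H2) follows from \eqref{upper} and the Lipschitz bound.

\textbf{Step 3: The remaining range.} Let $c_1>0$ be small. If $d(Q)\ge c_1N^{-1/2}$, take $d=\max\{d(Q),N^{-1/2}\}\lesssim d(Q)$. Then $\beta(Q)\lesssim d$, by Step 2 if $d\le d_0$ and by (F) otherwise.

Suppose that $d(Q)<c_1N^{-1/2}$. Then $\ell(Q)\le2^{-D}$ gives $16\ell(Q)^2\le T$. Let $y\in Y_{Q'}$, where $Q'$ is a neighbor of $Q^+$. By the first term of $\Psi$ and Theorem \ref{mono}, there is $t\in[4\ell(Q)^2,8\ell(Q)^2]$ with
\[
\sum_{x\in Y_Q\cup\{y\}}W(x,t)\lesssim Nd(Q)^2\le c_1^2 .
\]
Lemma \ref{fine}(i) gives $\dist(y,L_Q)\lesssim d(Q)\ell(Q)$. Hence $\beta(Q)\lesssim d(Q)$.
\end{proof}

\begin{corollary}\label{steep}
The heavy stopped cubes satisfy $\sum|Q|\lesssim\eta+\beta_1$.
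\end{corollary}
\begin{proof}
For each generation take a standard smooth partition of unity $\{\varphi_Q\}$, with $\varphi_Q$ supported in $2Q$. Put $f_0=0$ and $f_j=f_{j-1}+g_j$, where $g_j=\sum\varphi_Q(a_Q-f_{j-1})$ is summed over the heavy cubes of generation $j$. For such a cube $Q$, on $2Q$ we have $f_{j-1}=\sum\varphi_{Q'}a_{Q'}$, summed over the neighbors of $Q^+$. Hence
\[
|\nabla^ig_j|\lesssim2^{j(i-1)}\sum\beta(Q)1_{2Q},\qquad i=0,1,2 .
\]
Let $s_j^2=\sum\beta(Q)^2|Q|$, summed over the same cubes. For $j\le l$,
\[
\Big|\int\nabla g_j\cdot\nabla g_l\Big|\le\|\Delta g_j\|_{L^2}\|g_l\|_{L^2}\lesssim2^{j-l}s_js_l.
\]
So $f=\sum g_j$ satisfies $\int|\nabla f|^2\lesssim\sum s_j^2\lesssim\eta+\beta_1$, by (F), Proposition \ref{key} and Lemma \ref{pack}.

On a heavy stopped cube $Q$ we have $|f-a_Q|\lesssim\beta_1\ell(Q)$ and $|\nabla a_Q|>1/10$. By the divergence theorem, the mean of $\nabla f$ over $Q$ has norm at least $1/20$. These cubes are disjoint, so the claim follows.
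\end{proof}

\section{Volume estimates for critical sets and nodal sets}
\subsection{Critical points away from the planes}
For a good cube $Q$ of generation $\ge1$ and side $\ell$, put
\[
\cW(Q)=\{y\in X:\ y'\in Q,\ \ell<|y''-a_Q(y')|\le3\ell\}.
\]
Let $\sigma(Q)$ be the smallest dyadic $\sigma\le1/2$ such that all cubes $Q'\subset3Q$ with $\sigma\ell\le\ell(Q')\le\ell$ are good and have $d(Q')\le\sigma$. Put $\sigma(Q)=1$ if there is no such number.

\begin{proposition}\label{whit}
There is $b=b(n)>0$ such that
\[
\mu(\cW(Q))\lesssim K^2M|Q|\min\big\{(1-\eta)^p,\ (C\sigma(Q)^b)^{p-2}\big\}.
\]
\end{proposition}
\begin{proof}
By (F), no point of $\cW(Q)$ is active at scale $\ell$. So \eqref{inactive} gives the first bound. For the second we may assume that $\sigma=\sigma(Q)$ is small.

Let $y\in\cW(Q)$, and let $y^*$ be its orthogonal projection to $L_Q$. It lies above $\frac74Q$, and $\ell/2\le|y-y^*|\le3\ell$. Let $Q'\subset3Q$ be a cube of side $s\ell$ with $\sigma\le s\le1/2$. Summing $\beta\lesssim d\le\sigma$ over the intermediate generations, we see that $L_{Q'}$ is within $C\sigma\ell$ of $L_Q$ near $B_{Q'}$. The angle between the two planes is $\lesssim\sigma\log(1/s)$. Let $q_1=q_1(n)$ be large and $c_2=c_2(n)$ be small.

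\textbf{Case 1: $\sigma\ge c_2N^{-q_1}$.} Put $\sigma'=\max\{\sigma,N^{-1/2}\}\lesssim\sigma^{1/(2q_1)}$. Take the cube $Q'$ below $y^*$ with side in $[4\sigma'\ell,8\sigma'\ell)$, and take $x\in Y_{Q'}$. Let $V$ be parallel to $L_{Q'}$, and let $z_0$ be the projection of $y$ to $x+V^\perp$. Then $|z_0-y|\lesssim\sigma'\log(1/\sigma')\ell$, and $R=|z_0-x|\approx\ell$.

By Proposition \ref{key} with $d=\ell(Q')/R\approx\sigma'$, we may apply Proposition \ref{circle} with $S=S'=CN\sigma'^2$ and $\theta=C\sigma'^{1/6}$. It gives $t\approx\ell^2/N$ with $\PP_{x,t}(B_{2\theta R}(y))\ge e^{-\theta N}$. Put $H_0=\theta^{-n/2}e^{|y-x|^2/2t}H(x,t)$. Comparing the Gaussians on this ball, and using \eqref{comp},
\[
H(y,\theta t)\ge e^{-C\theta N}H_0,\qquad H(y,2\theta t)\le e^{C\theta N}H_0 .
\]
Since $\theta N\ge1$, Theorem \ref{mono} yields $\cN(y,\theta t)\lesssim\theta N$. This holds for every $y\in\cW(Q)$, with the same $\theta$. Now apply \eqref{low} with $N'=C\theta N$ and $\rho'=c\theta\ell/K$. Here $\rho'\ge r$ because $\ell(Q')\gtrsim\sqrt M\,r$. This gives the second bound, with $b=1/(12q_1)$.

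\textbf{Case 2: $\sigma<c_2N^{-q_1}$.} We show that $y$ cannot exist. Let $\mathbf e_1,\dots,\mathbf e_m$ be an orthonormal basis parallel to $L_Q$. From the sets $Y_{Q'}$ with $\ell(Q')=\sigma\ell$, choose $x_0$ within $C\sigma\ell$ of $y^*$, and $x_i$ within $C\sigma\ell$ of $y^*+\ell\mathbf e_i/(10N)$ for $1\le i\le m$. Put $R=|y-x_0|$.

As $\Psi(Q')\le\sigma^2$, \eqref{psi} gives $G(x_i,R)\lesssim\sigma^2$. Also $\ell$ is small because $d(Q)\le\sigma$, so $I(R)\subset(0,T/2]$. By Theorem \ref{mono}, $\cN(x_0,\cdot)$ is close to a single integer $k_0\approx N$ on $I(R)$. Moreover, there is $t$ with
\[
1\le2k_0t/R^2\le1+1/N,\qquad\sum_iW(x_i,t)\lesssim N^2\sigma^2 .
\]
Apply Lemma \ref{fine}(ii). In its coordinates, $y$ satisfies $|\zeta'|\le1$, $|w|^2=2k_0+O(1)$ and $|w|\approx\sqrt{k_0}$. On the ball of radius $cN^{-1/2}$ about $y$, Stirling's formula gives $|w|^{2k_0}\gamma\gtrsim N^{-1/2}\|w^{k_0}\|^2$.

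Let $\varrho=c_3N^{-n/2-1}$ with $c_3$ small. The error in Lemma \ref{fine}(ii) is $\lesssim N^{3/2}\sigma+\kappa$. This is negligible compared with $\varrho^nN^{-1/2}$ if $q_1,c_2$ and then $q$ are chosen suitably. Hence $\PP_{x_0,t}(B_{\varrho\sqrt t}(y))\gtrsim\varrho^nN^{-1/2}$. Put $H_0=e^{R^2/2t}H(x_0,t)$. As in Case 1,
\[
H(y,\varrho^2t)\gtrsim N^{-1/2}H_0,\qquad H(y,t/2N)\lesssim N^{n/2}H_0 .
\]
But $\nu(y,\cdot)\ge1/2$ by Corollary \ref{order}, so $H(y,\varrho^2t)\le\sqrt{2N}\,\varrho\,H(y,t/2N)$. This gives $1\lesssim N^{n/2+1}\varrho=c_3$, a contradiction.
\end{proof}

\subsection{The counting estimate}
\begin{proof}[Proof of Theorem \ref{count}]
Given $y\in X$, follow the cubes containing $y'$ for as long as they are good and $|y''-a_Q(y')|\le\ell(Q)$. This holds in generation $0$. Let $Q$ be the first cube for which it fails. If $Q$ is good, then $y\in\cW(Q)$ by (F).

Suppose that $Q$ is not good. A non-good cube is either stopped, or its parent has a non-good neighbor. Going up in this way, we reach a stopped cube $Q_*$ with $\ell(Q_*)\ge\ell(Q)$ and $y'\in5Q_*$. By the comparison of planes stated after (F), $y\in B_{Q_*}$.

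The stopped cubes with $\mu(B_{Q})>0$ are disjoint and lie in a fixed ball. So \eqref{dens} and Corollary \ref{steep} give
\begin{equation}\label{total}
\mu(X)\le C(n)c_0M+C(\eta+\beta_1)M+\sum_{Q\text{ good}}\mu(\cW(Q)).
\end{equation}

Let $Q$ be good with $\sigma(Q)=\sigma$. The defining property fails for $\sigma/2$. So there is a cube $Q'\subset3Q$ with $\sigma\ell(Q)/2\le\ell(Q')\le\ell(Q)$ that is either a maximal non-good cube, or is good with $d(Q')>\sigma/2$. (If a neighbor of $Q$ is not good, then $d(Q)\ge1$ and we take $Q'=Q$.) Each $Q'$ arises from $\lesssim\log(2/\sigma)$ cubes $Q$. By Lemma \ref{pack},
\[
\sum_{\sigma(Q)=\sigma}|Q|\lesssim\sigma^{-m-3}.
\]
By Proposition \ref{whit}, the last term of \eqref{total} is therefore at most
\[
CK^2M\sum_{\sigma\le1\text{ dyadic}}\sigma^{-m-3}\min\big\{(1-\eta)^p,(C\sigma^b)^{p-2}\big\}.
\]
This sum tends to $0$ as $p\to\infty$.

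Choose $c_0$ small, then $\beta_1$ and $\eta$ small, and then $p$ large. Now \eqref{total} contradicts $\mu(X)\ge c(n)M$. Hence $M_*\le C(n)$. Since $\cN\le C\Lambda$ on $E$, the theorem follows by covering $B_1$ with balls of radius $1/K$. The case $r>1/K$ is trivial.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
The argument is local, and for $n=2$ we add a dummy variable. So let $n\ge3$. By the inequalities of Caccioppoli and Poincar\'e and local boundedness, \eqref{doub} implies a doubling inequality for $|\nabla u|^2$ on small balls centered at points of $E_\Lambda$. It holds with exponent $\Lambda'=C(n,\lambda)\Lambda\ge\Lambda_0$ after any linear change of variables that normalizes a value of $A$.

Let $\eps=\Lambda'^{-q}$, and cover $B_1$ by $\lesssim s^{-n}$ balls of radius $s=c(n,\lambda)\eps r_0$. For each ball, change variables so that $A=I$ at its center and the ball is mapped into $B_1$, with dilation factor $\approx1/s$. If $\Omega(r_0)\le(C\Lambda)^{-p}$ with $p\ge2q$ and $C$ large, we are in the setting of Section 2.

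For $r\le s$, Theorem \ref{count} shows that an $r$-separated subset of $C(u)\cap E_\Lambda$ has at most $C\Lambda^ps^{-n}(s/r)^{n-2}$ points. Hence the volume is at most $C\Lambda^ps^{-2}r^2$. For $r>s$ this bound is trivial. It remains to enlarge $p$ by $2q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lip}]
In the H\"older case take $r_0=c\Lambda^{-p/(2\alpha)}$. For Lipschitz $A$, the frequency monotonicity of Garofalo--Lin \cite{GL}, applied to $u-u(x)$, gives \eqref{doub} at every $x\in B_1$ with $\Lambda\le C(1+N)$; see also \cite{CNV,NV}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nodal}]
The function $v=u(x)x_{n+1}$ solves the equation with matrix $A\oplus1$. Let $x\in Z(u)\cap E_\Lambda$. Then $(x,0)\in C(v)$ because $u$ is H\"older continuous, and $v$ satisfies \eqref{doub} at $(x,0)$ with exponent $C\Lambda$.

Repeat the proof of Theorem \ref{main} in $\R^{n+1}$. Only $\lesssim s^{-n}$ balls are needed to cover $B_1\times\{0\}$. So an $r$-separated subset of $Z(u)\cap E_\Lambda$ has at most $C\Lambda^ps^{-n}(s/r)^{n-1}$ points, which gives the claim.
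\end{proof}

\appendix
\section{Sharpness of the square-Dini condition}
As in the appendix of \cite{JW}, the example comes from a quasicircle and the Ahlfors--Becker extension formula. We use a lacunary series to prescribe the modulus of continuity.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\delta>0$ be small and $b_k=\delta\omega(4^{-k})$, so that $\sum b_k^2=\infty$. Constants may depend on $\omega(1)$. For $z=x+iy$ with $y>0$, put $g(z)=\sum_{k\ge1}b_ke^{i2^kz}$, and let $\Phi$ be a primitive of $e^g$. Since $t^{-1/4}\omega(t)$ is nonincreasing,
\begin{equation}\label{lac}
y|g'|+y^2|g''|\lesssim\delta\,\omega(\min\{y^2,1\}).
\end{equation}
Hence $y^{1/4}\lesssim|\Phi'|\lesssim y^{-1/4}$ for $y\le1$. Also $\Phi(z)-z$ is bounded and $2\pi$-periodic.

For $y<0$ define $\Phi(z)=\Phi(\bar z)+(z-\bar z)\Phi'(\bar z)$. Then $\Phi$ is continuous, belongs to $W^{1,2}_{loc}(\mathbb C)$, and equals $z+O(1)$. Its Beltrami coefficient is $(z-\bar z)g'(\bar z)=O(\delta)$ for $y<0$. So $\Phi$ is quasiregular of degree one, and therefore quasiconformal. Let $\Gamma=\Phi(\R)$.

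The function $v=\operatorname{Im}\Phi^{-1}$ has nodal set $\Gamma$. It solves \eqref{eq} with $A\circ\Phi=D\Phi\,D\Phi^T/\det D\Phi$. This matrix equals $I$ for $y>0$. For $y<0$ it is a smooth function of $(z-\bar z)g'(\bar z)e^{2i\operatorname{Im}g(\bar z)}$. By quasisymmetry,
\[
\rho:=\dist(\Phi(z),\Gamma)\approx|\Phi(z)-\Phi(\bar z)|=2|y||\Phi'(\bar z)|\gtrsim\min\{y^2,1\}.
\]
So \eqref{lac} gives $|A-I|+\rho|\nabla A|\lesssim\delta\omega(\rho)$. Since $\omega(t)/t$ is nonincreasing, $A$ has modulus of continuity $\lesssim\delta\omega$. This is at most $\omega$ for small $\delta$.

If $\Phi([0,2\pi])$ had finite length, the Poisson formula would bound $\int_0^{2\pi}|\Phi'(x+iy)|\,dx$ uniformly in $y>0$. However, $|\Phi'|=\prod_k\exp(b_ke^{-2^ky}\cos2^kx)$, and each factor has nonnegative Fourier coefficients. The mean of the product is thus at least the product of the means. The latter is at least $\prod_k(1+\frac14b_k^2e^{-2^{k+1}y})$, which tends to infinity as $y\to0$. After a translation, $\mathcal H^1(\Gamma\cap B_{1/2})=\infty$.

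By quasisymmetry, $\osc_{B_{2\rho}(x)}v\lesssim\osc_{B_\rho(x)}v$ for all $x$ and $\rho$. With local boundedness this gives \eqref{doub} everywhere. Adding dummy variables proves the statement about nodal sets.

For $n\ge3$ take $u=v(x_1,x_2)x_3$, with the matrix $A\oplus I$. The supremum of $|u-u(x)|$ over a cube of side $\rho$ centered at $x$ is comparable to
\[
(|x_3|+\rho)\osc_{B_\rho(x_1,x_2)}v+\rho|v(x_1,x_2)| .
\]
This quantity is doubling in $\rho$, so \eqref{doub} holds everywhere. Finally, $S(u)\supset\Gamma\times\{0\}\times\R^{n-3}$, and this set has infinite $\mathcal H^{n-2}$-measure in $B_1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ca} L. Carleson, On mappings, conformal at the boundary, J. Analyse Math. 19 (1967).
\bibitem{CNV} J. Cheeger, A. Naber, D. Valtorta, Critical sets of elliptic equations, Comm. Pure Appl. Math. 68 (2015).
\bibitem{DS} G. David, S. Semmes, Singular integrals and rectifiable sets in $\R^n$, Ast\'erisque 193 (1991).
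\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro, D. Valtorta, Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps, Comment. Math. Helv. 93 (2018).
\bibitem{DK} H. Dong, S. Kim, On $C^1$, $C^2$, and weak type-$(1,1)$ estimates for linear elliptic operators, Comm. Partial Differential Equations 42 (2017).
\bibitem{FGJW} B. Foster, J. Greilhuber, X. Jiang, Z. Wang, Sharp upper bounds for critical sets of harmonic functions, arXiv:2612.11442.
\bibitem{GL} N. Garofalo, F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, Indiana Univ. Math. J. 35 (1986).
\bibitem{HHL} Q. Han, R. Hardt, F.-H. Lin, Geometric measure of singular sets of elliptic equations, Comm. Pure Appl. Math. 51 (1998).
\bibitem{HHHN} R. Hardt, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, N. Nadirashvili, Critical sets of solutions to elliptic equations, J. Differential Geom. 51 (1999).
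\bibitem{HJ} Y. Huang, W. Jiang, Volume estimates for singular sets and critical sets of elliptic equations with H\"older coefficients, arXiv:2309.08089.
\bibitem{JW} W. Jiang, J. Wang, Geometric sets of elliptic equations with Dini coefficients, arXiv:2609.17224.
\bibitem{KSU} C. Kenig, J. Sj\"ostrand, G. Uhlmann, The Calder\'on problem with partial data, Ann. of Math. 165 (2007).
\bibitem{Lin} F.-H. Lin, Nodal sets of solutions of elliptic and parabolic equations, Comm. Pure Appl. Math. 44 (1991).
\bibitem{Lo} A. Logunov, Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure, Ann. of Math. 187 (2018).
\bibitem{NV} A. Naber, D. Valtorta, Volume estimates on the critical sets of solutions to elliptic PDEs, Comm. Pure Appl. Math. 70 (2017).
\bibitem{NV2} A. Naber, D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, Ann. of Math. 185 (2017).
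\bibitem{OA} OpenAI, Power-law violations of Yau's nodal upper bound, preprint (2026), github.com/openai/math.
\bibitem{Po} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996).
\bibitem{SZ} Z. Shen, J. Zhuge, A near-quadratic bound for critical sets of harmonic functions, arXiv:2611.29500.
\bibitem{WZ} Z. Wang, J. Zhu, Bounds of singular sets for elliptic equations in $C^{1,Dini}$ domains with singular potentials, arXiv:2609.21988.
\end{thebibliography}

\end{document}
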